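\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\bar\partial}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\cf}{\mathsf{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\renewcommand{\epsilon}{\varepsilon}

\title{Approximate Zero Modes and Morse Integrals\\ on a Compact Complex Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a holomorphic line bundle on a compact complex manifold $X$ of dimension $n$.
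We prove Demailly's conjectured formula
\[
\vol(L)\,=\,\inf_{u\in c_1(L)}\int_{\{u>0\}}u^n
\]
with no algebraicity or K\"ahler assumption on $X$. The formula also holds for all real $(1,1)$-classes on a K\"ahler manifold, and its analogue holds in every degree on a compact complex surface. We deduce the transcendental Morse inequality $\Vol(\alpha-\beta)\ge\alpha^n-n\alpha^{n-1}\beta$ for semi-positive classes on any $X$, and for nef classes when $X$ is K\"ahler. We also show that, in every degree, the Morse integral of a fixed metric counts the sub-exponentially small eigenvalues of the Kodaira Laplacian. This last result comes from cutting off exact solutions where they are small, as in Elton's approximate zero modes for the Pauli operator.
\end{abstract}

\section{Introduction}

Let $X$ be a compact connected complex manifold of dimension $n$ with a Hermitian metric $\omega$, and let $L$ be a holomorphic line bundle on $X$ with a smooth Hermitian metric $h$. Locally $h=e^{-\phi}$, and the curvature form is $\theta=dd^c\phi$, where $dd^c=\frac{i}{2\pi}\partial\db$. For a real $(1,1)$-form $u$, closed or not, let $X(u,q)$ be the set on which $u$ has $q$ negative and $n-q$ positive eigenvalues. The \emph{Morse integrals} of $u$ are
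\[
m_q(u)=\int_{X(u,q)}(-1)^qu^n,\quad 0\le q\le n.
\]
Let $\cf^q_k(\lambda)$ be the number of eigenvalues, not exceeding $\lambda$, of the Kodaira Laplacian $\db\db^*+\db^*\db$ on $(0,q)$-forms with values in $L^k$. The limit $k\to\infty$ is a strong field limit, with $k\theta$ as the magnetic field. Demailly \cite{D85} proved that
\begin{equation}\label{upper:eq}
\limsup_{k\to\infty}\frac{n!}{k^n}\,\cf^q_k(\lambda_k)\le m_q(\theta)
\quad\text{whenever $\lambda_k=o(k)$.}
\end{equation}
Taking $\lambda_k=0$ gives the holomorphic Morse inequalities
\begin{equation}\label{morse:eq}
\hat h^q(L):=\limsup_{k\to\infty}\frac{n!}{k^n}\dim H^q(X,L^k)\le m_q(\theta).
\end{equation}
These can be far from equalities. In contrast, \eqref{upper:eq} remains sharp down to exponentially small energies.

\begin{thm}\label{azm:thm}
Let $0\le q\le n$. For each $\epsilon>0$ there exists $\tau>0$ such that
\[
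\liminf_{k\to\infty}\frac{n!}{k^n}\,\cf^q_k(e^{-\tau k})\ge m_q(\theta)-\epsilon.
\]
In particular $n!\,k^{-n}\cf^q_k(\lambda_k)\to m_q(\theta)$ if $\lambda_k=o(k)$ and $\log\lambda_k=o(k)$.
\end{thm}

The model for this result is Elton's theorem \cite{E} that the Pauli operator on a planar region has $\frac{t}{2\pi}\int|B|+o(t)$ sub-exponentially small eigenvalues in the field $tB$. He called the corresponding states \emph{approximate zero modes}. For the trivial bundle on a Riemann surface, Hitrik, Sj\"ostrand and Vogel \cite{HSV} obtained a Weyl law at a fixed rate $\tau$ from a double obstacle problem; see also \cite{B14}. In higher dimensions the asymptotic formula in Theorem \ref{azm:thm} was known for some sequence $\lambda_k=o(k)$ \cite{B04}, and for $\lambda_k=k^{-N}$ \cite{HM}.

\medskip

Thus the discrepancy in \eqref{morse:eq} is made up of approximate zero modes which are not exact. One can try to remove them by changing the metric. Demailly \cite{D10,D11} asked whether this is always possible, that is, whether
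\begin{equation}\label{conj:eq}
\hat h^q(L)=\inf_{u\in c_1(L)}m_q(u)
\end{equation}
on every compact complex manifold. The central case is $q=0$, where $\hat h^0(L)$ is the \emph{volume} $\vol(L)$.

The question also makes sense without a line bundle. A (real Bott--Chern) \emph{class} is a set $\alpha=\{\theta+dd^cf:f\in C^\infty(X,\mathbb R)\}$, where $\theta$ is a smooth closed real $(1,1)$-form. It is \emph{pseudoeffective} if there is a positive current of the form $T=\theta+dd^c\psi$. Following Boucksom \cite{Bo} set
\[
\Vol(\alpha)=\sup_T\int_XT_\ac^n,
\]
where $T$ runs over these currents and $T_\ac$ is the absolutely continuous part of $T$. If there are no such currents set $\Vol(\alpha)=0$. We can now state the main theorem.

\begin{thm}\label{main:thm}
Let $X$ be any compact complex manifold.
\begin{itemize}
\item[(i)] For every class $\alpha$ we have $\inf_{u\in\alpha}m_0(u)\le\Vol(\alpha)$.
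\item[(ii)] For every holomorphic line bundle $L$ we have $\inf_{u\in c_1(L)}m_0(u)=\vol(L)$.
\item[(iii)] If $X$ is K\"ahler then equality holds in (i).
\end{itemize}
\end{thm}

Demailly \cite{D11} proved (ii) for projective manifolds, and \eqref{conj:eq} in all degrees for projective surfaces. His argument rests on the orthogonality estimate of \cite{BDPP}, which Witt Nystr\"om \cite{WN} later extended to all classes on a projective manifold. For line bundles which are not pseudoeffective, (ii) follows from work of Yang \cite{Y}. Our proof needs no orthogonality estimate. It has the following consequences.

\begin{cor}\label{surf:cor}
On any compact complex surface, \eqref{conj:eq} holds for $q=0,1,2$.
\end{cor}

\begin{cor}\label{tmi:cor}
Suppose that the classes $\alpha$ and $\beta$ contain semi-positive smooth forms, or that $X$ is K\"ahler and $\alpha$ and $\beta$ are nef. Then
\[
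\Vol(\alpha-\beta)\ge\alpha^n-n\,\alpha^{n-1}\beta.
\]
\end{cor}

\begin{cor}\label{deep:cor}
For any $X$, $L$, $h$ and $\omega$ we have
\[
\lim_{\tau\to\infty}\,\limsup_{k\to\infty}\frac{n!}{k^n}\,\cf^0_k(e^{-\tau k})=\vol(L).
\]
\end{cor}

The inequality in Corollary \ref{tmi:cor} was conjectured in \cite{BDPP}. On a K\"ahler manifold it implies that the pseudoeffective and movable cones are dual (see \cite{BDPP} and the appendix to \cite{WN}). Popovici \cite{P16}, improving on Xiao \cite{X}, proved in the K\"ahler case that the left hand side is positive when the right hand side is. The full inequality was obtained for projective manifolds in \cite{WN}. Results for non-K\"ahler manifolds under a bounded mass hypothesis, which we do not make, can be found in \cite{GL,BGL}.

\begin{rem}
We have a recollection, which we have not been able to confirm, that a proof of the K\"ahler case of Corollary \ref{tmi:cor} was announced by Tosatti in 2026. If so, priority for that case and its consequences on K\"ahler manifolds lies there, and the methods may overlap. Theorem \ref{azm:thm} and our statements for non-K\"ahler manifolds lie outside the scope of the K\"ahler inequality.
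\end{rem}

\begin{rem}[Method]
The idea we take from \cite{E} for Theorem \ref{azm:thm} is to give up exact zero modes, cut them off where they are exponentially small, and count the resulting states by the flux through the region that carries them. Section \ref{azm:sec} follows this literally. Section \ref{morse:sec} is logically independent of it, but has loosely analogous steps for potentials, which play the role of $k^{-1}\log|s|^2$ for sections $s$. A singular potential is cut off at a great depth. The error is absorbed by adding to $\theta$ a positive form of small mass, and the count is the flux through the contact set of an envelope. The essential point is that the added form need not be closed.
\end{rem}

\begin{rem}[Limitations]
We make no claim about \eqref{conj:eq} for $0<q<n$ when $n\ge3$, or about a Weyl law at a fixed rate $\tau$. We do not prove the stronger conjecture of \cite{BDPP} that $\Vol(\alpha)\ge m_0(u)-m_1(u)$ for all $u\in\alpha$. For a general class on a non-K\"ahler manifold we prove neither equality in Theorem \ref{main:thm}(i), nor that $\Vol(\alpha)>0$ yields a K\"ahler current.
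\end{rem}

Section \ref{pre:sec} lists the results we quote, and establishes the basic properties of envelopes and of the real gauge. Theorem \ref{azm:thm} is proved in Section \ref{azm:sec} by reduction to constant fields on balls. Theorem \ref{main:thm} and its corollaries are proved in Section \ref{morse:sec}.

\subsection*{Notation}

For a smooth real $(1,1)$-form $\gamma$, a quasi-plurisubharmonic function $v$ is called \emph{$\gamma$-psh} if $\gamma+dd^cv\ge0$. We write $(u)^n_+$ for the form equal to $u^n$ where $u>0$ and to $0$ elsewhere, so that $m_0(u)=\int_X(u)^n_+$. Morse integrals of forms with bounded measurable coefficients are defined as for smooth forms. We set $\osc f=\max f-\min f$. The measure $|\cdot|$ and the space $L^1$ refer to $\omega^n$.

\section{Preliminaries}\label{pre:sec}

Besides \eqref{upper:eq} we use the following published results. In each of them $X$ is an arbitrary compact complex manifold unless stated otherwise.

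\begin{itemize}
\item[(A)] (Demailly \cite{D92}.) If the class of $\theta$ is pseudoeffective and $\epsilon>0$, there is a continuous function $\psi:X\to[-\infty,\infty)$ such that $\{\psi=-\infty\}$ is a proper analytic subset, off which $\psi$ is smooth and $\theta+dd^c\psi\ge-\epsilon\omega$.

\item[(B)] (Chu and Zhou \cite{CZ}.) If $\omega'$ is any Hermitian metric and $g$ is smooth, then $\sup\{v:v\le g,\ \text{$v$ is $\omega'$-psh}\}$ belongs to $C^{1,1}(X)$.

\item[(C)] (Lamari \cite{La}.) If the class of $\theta$ is not pseudoeffective, there is a Hermitian metric $\omega'$ with $dd^c\omega'^{\,n-1}=0$ (a Gauduchon metric) and $\int_X\theta\wedge\omega'^{\,n-1}<0$. We also use the standard fact that, for any Gauduchon metric $\omega'$, every class contains a form with constant $\omega'$-trace. This constant has the sign of $\int_X\theta\wedge\omega'^{\,n-1}$.

\item[(D)] (Popovici \cite{P08}; Boucksom \cite{Bo} in the K\"ahler case.) For any holomorphic line bundle, $\Vol(c_1(L))=\vol(L)$.

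\item[(E)] (\cite{Bo} together with \cite{BD,DT}.) If $X$ is K\"ahler then $\Vol(\alpha)\le m_0(u)$ for all $u\in\alpha$.
\end{itemize}
Only (A)--(C) are needed for Theorem \ref{main:thm}(i) and Corollary \ref{tmi:cor}.

\begin{rem}\label{smooth:rem}
If $f\in C^{1,1}(X)$, mollification gives smooth $f_i$ for which $dd^cf_i$ is uniformly bounded and converges to $dd^cf$ almost everywhere. The integrand of $m_q(u)$ is a continuous function of $u$, since it vanishes when $u$ is degenerate. Hence $m_q(\theta+dd^cf_i)\to m_q(\theta+dd^cf)$ for all $q$. In the same way, intersection numbers of classes can be computed with $C^{1,1}$ potentials.
\end{rem}

For a smooth real $(1,1)$-form $\gamma$, not assumed closed, set
\[
P_\gamma=\sup\{v:v\le0,\ \text{$v$ is $\gamma$-psh}\}.
\]
If there is at least one such $v$ then $P_\gamma$ is $\gamma$-psh, because its upper semi-continuous regularisation is a competitor.

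\begin{lem}\label{env:lem}
Suppose $\gamma+dd^c\rho>0$ for some smooth $\rho$. Then $P_\gamma\in C^{1,1}(X)$. Almost everywhere on $\{P_\gamma=0\}$ we have $dd^cP_\gamma=0$. Almost everywhere on $\{P_\gamma<0\}$ the semi-positive form $\gamma+dd^cP_\gamma$ is degenerate.
\end{lem}

\begin{proof}
The function $P_\gamma-\rho$ is the envelope in (B) with $\omega'=\gamma+dd^c\rho$ and $g=-\rho$, so it is $C^{1,1}$. The second derivatives of a $C^{1,1}$ function vanish almost everywhere on each of its level sets.

At almost every point $x$, the function $P_\gamma$ has a second order Taylor polynomial $Q$ whose coefficients are its weak derivatives. Suppose that $P_\gamma<0$ and $\gamma+dd^cP_\gamma>0$ at such a point, and take coordinates centred at $x$. For a small fixed $\delta>0$, the functions $Q_r=Q+\delta(r^2-2|z|^2)$ are $\gamma$-psh on a neighbourhood of $x$ independent of $r$. If $r$ is small then $Q_r<0$ on $\{|z|\le r\}$, and $Q_r<P_\gamma$ near $\{|z|=r\}$. Replacing $P_\gamma$ by $\max\{P_\gamma,Q_r\}$ on this ball gives a competitor which exceeds $P_\gamma$ at $x$, a contradiction.
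\end{proof}

Changing $h$ to $he^{-f}$ is the real gauge transformation used in \cite{E}. It alters the norms but not the operator $\db$. The next lemma follows from this by a familiar variational argument (compare \cite{Do}).

\begin{lem}\label{gauge:lem}
Let $f$ be smooth and let $\omega'$ be a Hermitian metric. Let $\widetilde\cf^q_k$ be the counting function defined by $he^{-f}$ and $\omega'$. There is a constant $C$, depending only on $\omega$ and $\omega'$, such that for all $\lambda\ge0$
\[
\cf^q_k(\lambda)\le\widetilde\cf^q_k\bigl(Ce^{k\osc f}\lambda\bigr)
\quad\text{and}\quad
\widetilde\cf^q_k(\lambda)\le\cf^q_k\bigl(Ce^{k\osc f}\lambda\bigr).
\]
\end{lem}

\begin{proof}
Let $s^p(\lambda)$ count the eigenvalues in $(0,\lambda]$ of $\db^*\db$ on $L^k$-valued $(0,p)$-forms, with $s^{-1}=0$. The Hodge decomposition gives
\[
\cf^q_k(\lambda)=\dim H^q(X,L^k)+s^{q-1}(\lambda)+s^q(\lambda).
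\]
Now $\db$ maps the smooth $(0,p)$-forms orthogonal to $\ker\db$ bijectively onto the exact $(0,p+1)$-forms, and its inverse selects the primitive of least norm. Hence $s^p(\lambda)$ is the largest dimension of a space of exact $(0,p+1)$-forms $w$ on which
\[
\norm{w}^2\le\lambda\,\inf\{\norm{v}^2:\db v=w\}.
\]
The change of metrics multiplies each squared norm by a factor between $C^{-1/2}e^{-k\max f}$ and $C^{1/2}e^{-k\min f}$. The cohomology is unchanged, so both inequalities follow.
\end{proof}

\section{Approximate Zero Modes}\label{azm:sec}

\subsection{Constant field on a ball}

Give $\C^n$ the Euclidean metric. Write $z=(z',z'')\in\C^q\times\C^{n-q}$, set $\phi_0(z)=|z''|^2-|z'|^2$, and use the weight $e^{-k\phi_0}$. A ball $B$ of radius $r$ satisfies $\int_B|(dd^c\phi_0)^n|=r^{2n}$.

\begin{prop}\label{ball:prop}
Let $r>0$ and $\epsilon\in(0,1/3)$. For large $k$ there is a space of smooth $(0,q)$-forms, compactly supported in $\{|z|<r\}$, which has dimension $(1-3\epsilon)^nr^{2n}k^n/n!+O(k^{n-1})$ and on which
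\[
\norm{\db v}^2+\norm{\db^*v}^2\le Ce^{-\epsilon^2r^2k}\norm{v}^2.
\]
The constant $C$ is independent of $k$.
\end{prop}

\begin{proof}
Let $p$ be a polynomial in $(\bar z',z'')$ of degree at most $d=\lfloor(1-3\epsilon)r^2k\rfloor-n$. These polynomials form a space of dimension $\binom{d+n}{n}$. Set
\[
v_p=p\,e^{-k|z'|^2}\,d\bar z_1\wedge\dots\wedge d\bar z_q.
\]
Then $\db v_p=0$, since the coefficient is holomorphic in $z''$. Also $\db^*v_p=0$, since $e^{-k\phi_0}pe^{-k|z'|^2}=pe^{-k|z''|^2}$ is anti-holomorphic in $z'$. Choose a smooth real cut-off $\chi$, compactly supported in $\{|z|<r\}$ and equal to $1$ on $\{|z|^2\le(1-\epsilon)r^2\}$. For $v=\chi v_p$ we get
\[
|\db v|^2+|\db^*v|^2=|\db\chi|^2|v_p|^2.
\]

Up to a constant factor, $|v_p|^2e^{-k\phi_0}=|p|^2e^{-k|z|^2}$. The homogeneous parts of $p$ are orthogonal on spheres, so the distribution of this density with respect to $s=|z|^2$ is $w(s)\,ds$, where
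\[
w(s)=\sum_{m=0}^dc_ms^{m+n-1}e^{-ks},\quad c_m\ge0.
\]
For $s\ge(1-2\epsilon)r^2$ we have $(m+n-1)/s-k\le-\epsilon k$. Hence $e^{\epsilon ks}w(s)$ is non-increasing in this range, and
\[
\int_{(1-\epsilon)r^2}^{r^2}w(s)\,ds
\le e^{-\epsilon^2r^2k}\int_{(1-2\epsilon)r^2}^{(1-\epsilon)r^2}w(s)\,ds
\le e^{-\epsilon^2r^2k}\norm{v}^2.
\]
The form $\db\chi$ is supported where $(1-\epsilon)r^2\le s\le r^2$, so the estimate follows.
\end{proof}

\subsection{Localisation}

For a variable field and $0<q<n$ we have no exact local zero modes to cut off. Instead we make the field constant on many balls, by a real gauge transformation whose cost is less than the gain in Proposition \ref{ball:prop}.

\begin{lem}\label{loc:lem}
Let $\epsilon\in(0,1/3)$. There are $r_*>0$, a smooth function $f$ and finitely many coordinate balls $B\subset X$, with disjoint closures and radii $r_B\ge r_*$, such that:
\begin{itemize}
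\item[(i)] $\osc f\le\epsilon^2r_*^2/2$;
\item[(ii)] on each $B$, in coordinates centred on $B$ and a suitable holomorphic frame, $he^{-f}=e^{-\phi_0}$;
\item[(iii)] $\sum_Br_B^{2n}\ge\frac{1-\epsilon}{1+\epsilon}\,(m_q(\theta)-2\epsilon)$.
\end{itemize}
\end{lem}

\begin{proof}
By the Vitali covering theorem we can choose finitely many closed disjoint balls in $(0,1)^{2n}$ with total volume at least $1-\epsilon$. Let $r_0$ be the smallest of their radii and set $\eta=\epsilon^2r_0^2/4$.

Each point of $X(\theta,q)$ lies in a chart, trivialising $L$, on which the complex Hessian of $\phi-\phi_0$ has norm at most $\eta$ and $|\theta^n|\le(1+\epsilon)|(dd^c\phi_0)^n|$. Choose finitely many disjoint open sets $V_i$, each relatively compact in such a chart, with $\sum_i\int_{V_i}|\theta^n|\ge m_q(\theta)-\epsilon$. In each of these charts take a grid of side $\ell$, and retain the cubes contained in $V_i$. If $\ell$ is small, the integral of $|\theta^n|$ over the retained cubes is at least $m_q(\theta)-2\epsilon$. Put a scaled copy of our collection of balls in each retained cube. Then $r_*:=r_0\ell\le r_B\le\ell/2$, and (iii) holds.

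Let $B$ have centre $c$. Taylor's theorem gives a holomorphic polynomial $G_B$ such that
\[
|\phi(z)-\re G_B(z)-\phi_0(z-c)|\le\eta\ell^2/4+o(\ell^2),\quad z\in\overline B,
\]
uniformly in $B$. Fix $\ell$ so small that the right hand side is less than $\eta\ell^2$. Using cut-offs with disjoint supports we obtain a smooth $f$ with $|f|\le\eta\ell^2$ and $\phi+f=\re G_B+\phi_0(\cdot-c)$ on each $B$. This gives (i). Multiplying the frame by $e^{G_B/2}$ gives (ii).
\end{proof}

\subsection{Proof of Theorem \ref{azm:thm}}

Take $f$ and the balls from Lemma \ref{loc:lem}, and choose a Hermitian metric $\omega'$ which is Euclidean on each ball. The test spaces given by Proposition \ref{ball:prop} for different balls have disjoint supports. In the notation of Lemma \ref{gauge:lem}, the min-max principle therefore gives
\[
\widetilde\cf^q_k\bigl(Ce^{-\epsilon^2r_*^2k}\bigr)\ge(1-3\epsilon)^n\,\frac{k^n}{n!}\sum_Br_B^{2n}-O(k^{n-1}).
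\]
Set $\tau=\epsilon^2r_*^2/3$. By Lemmas \ref{gauge:lem} and \ref{loc:lem}(i), the left hand side is at most $\cf^q_k(e^{-\tau k})$ for large $k$. Hence
\[
\liminf_{k\to\infty}\frac{n!}{k^n}\,\cf^q_k(e^{-\tau k})\ge(1-3\epsilon)^n\,\frac{1-\epsilon}{1+\epsilon}\,(m_q(\theta)-2\epsilon).
\]
The right hand side tends to $m_q(\theta)$ as $\epsilon\to0$, which proves the first assertion. If $\log\lambda_k=o(k)$ then $\lambda_k\ge e^{-\tau k}$ eventually, for every $\tau>0$. The second assertion thus follows from the first and \eqref{upper:eq}. \qed

\begin{rem}
With $\epsilon$ and $\tau$ as in Theorem \ref{azm:thm}, Lemma \ref{gauge:lem} and \eqref{upper:eq} show that $m_q(\theta+dd^cf)\ge m_q(\theta)-\epsilon$ whenever $\osc f<\tau$. So the Morse integrals are lower semi-continuous under uniform convergence of metrics. Approximate zero modes cannot be removed by a uniformly small change of $h$.
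\end{rem}

\section{Morse Integrals}\label{morse:sec}

\subsection{Cut-off potentials}

In this subsection and the next, $\alpha$ is a pseudoeffective class and $\theta\in\alpha$. Fix $C_0>0$ with $\theta\ge-C_0\omega$.

\begin{lem}\label{cut:lem}
There are smooth functions $a_j$ and $\rho_j$, $j\ge1$, such that $0\le a_j\le C_0+2$, $a_j\to0$ in $L^1$, and
\[
\theta+a_j\omega+dd^c\rho_j>0.
\]
\end{lem}

\begin{proof}
Let $\psi$ be given by (A) with $\epsilon=1/j$. The set $\{\psi=-\infty\}$ is null, so we can choose $M$ with $|\{\psi<2-M\}|\le1/j$. Take a smooth convex function $\chi$ with $\chi(t)=0$ for $t\le-1$ and $\chi(t)=t$ for $t\ge1$; in particular $0\le\chi'\le1$. The function $\rho_j=\chi(\psi+M)$ is smooth on $X$, as it vanishes near the poles of $\psi$. With $K=\{\psi\le1-M\}$, convexity gives
\[
\theta+dd^c\rho_j\ge(1-\chi')\,\theta+\chi'\,(\theta+dd^c\psi)\ge-(j^{-1}+C_0\one_K)\,\omega,
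\]
where the term containing $\psi$ is read as $0$ wherever $\chi'=0$. Choose a smooth $\kappa:X\to[0,1]$ which equals $1$ on the compact set $K$ and vanishes outside $\{\psi<2-M\}$. Then $a_j=2j^{-1}+C_0\kappa$ has the required properties.
\end{proof}

In general $\theta+a_j\omega$ is not closed, even when $\omega$ is K\"ahler. Lemma \ref{env:lem} applies to it nevertheless.

\subsection{Convergence of the contact sets}

\begin{prop}\label{seq:prop}
There are forms $u_j\in\alpha$ such that
\[
\limsup_{j\to\infty}m_0(u_j)\le\Vol(\alpha)
\quad\text{and}\quad
\lim_{j\to\infty}m_n(u_j)=0.
\]
\end{prop}

\begin{proof}
With $a_j$ as in Lemma \ref{cut:lem} set
\[
P=P_\theta,\quad P_j=P_{\theta+a_j\omega},\quad D=\{P=0\},\quad D_j=\{P_j=0\}.
\]
Since $\alpha$ is pseudoeffective, $P$ is $\theta$-psh. Since $a_j\ge0$ we have $P\le P_j\le0$, and so $D\subseteq D_j$. Each $P_j$ is $C^{1,1}$ by Lemma \ref{env:lem}. In view of Remark \ref{smooth:rem}, it suffices to prove the two limits for $u_j=\theta+dd^cP_j$.

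Put $T_j=u_j+a_j\omega\ge0$. Where $u_j$ is negative definite we have $0<-u_j\le a_j\omega$. Thus $m_n(u_j)\le\int_Xa_j^n\,\omega^n\to0$.

Almost everywhere off $D_j$ the form $T_j$ is degenerate, so $u_j\le T_j$ is not positive definite. Almost everywhere on $D_j$ we have $u_j=\theta$. Hence
\begin{equation}\label{flux:eq}
m_0(u_j)=\int_{D_j}(\theta)^n_+.
\end{equation}

The functions $P_j$ lie between $P$ and $0$, and $dd^cP_j\ge-C\omega$ with $C$ independent of $j$. They are therefore relatively compact in $L^1$. As $a_j\to0$ in $L^1$, any limit point agrees almost everywhere with a $\theta$-psh function $v$ satisfying $P\le v\le0$. The definition of $P$ forces $v=P$. Thus $P_j\to P$ in $L^1$. For any $\delta>0$,
\[
D_j\setminus D\subseteq\{-\delta<P<0\}\cup\{P_j-P\ge\delta\}.
\]
Letting $j\to\infty$ and then $\delta\to0$ shows that $|D_j\setminus D|\to0$. By \eqref{flux:eq},
\begin{equation}\label{limit:eq}
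\lim_{j\to\infty}m_0(u_j)=\int_D(\theta)^n_+.
\end{equation}

It remains to bound this flux by the volume. Almost everywhere on $D\subseteq D_j$ we have $0\le T_j=\theta+a_j\omega$. This shows that $\theta\ge0$ almost everywhere on $D$. Since $T_j\ge0$ everywhere, it also shows that $T_j\ge\one_D\theta$ on $X$. Now $T_j$ converges weakly to the positive current $T=\theta+dd^cP$, so $T\ge\one_D\theta$. Taking absolutely continuous parts gives $T_\ac\ge\one_D\theta\ge0$ almost everywhere. Therefore
\[
\int_D(\theta)^n_+\le\int_XT_\ac^n\le\Vol(\alpha).
\]
Together with \eqref{limit:eq} this completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main:thm}}

If $\alpha$ is pseudoeffective then (i) is contained in Proposition \ref{seq:prop}. Otherwise we argue as in \cite{Y}. By (C) some $u\in\alpha$ has negative trace with respect to a Hermitian metric. Then $X(u,0)$ is empty and $m_0(u)=0$.

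For a line bundle, \eqref{morse:eq}, part (i) and (D) give
\[
\vol(L)\le\inf_{u\in c_1(L)}m_0(u)\le\Vol(c_1(L))=\vol(L),
\]
which is (ii). Part (iii) follows from (i) and (E). \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{surf:cor}]
We first find $u_j\in c_1(L)$ with
\begin{equation}\label{both:eq}
m_0(u_j)\to\vol(L)\quad\text{and}\quad m_2(u_j)\to\vol(L^{-1}),
\end{equation}
at least one of these limits being zero. Note that $m_0(u)\ge\vol(L)$ and $m_2(u)=m_0(-u)\ge\vol(L^{-1})$ for all $u\in c_1(L)$, by \eqref{morse:eq}.

If $c_1(L)$ is pseudoeffective, Proposition \ref{seq:prop} and (D) therefore give \eqref{both:eq}, with second limit zero. The case when $-c_1(L)$ is pseudoeffective is symmetric. Otherwise (C) provides Gauduchon metrics for which $\int_X\theta\wedge\omega'$ takes either sign. On a surface these metrics form a convex set, so the integral vanishes for one of them. Some $u\in c_1(L)$ then has zero trace, whence $m_0(u)=m_2(u)=0$, and we take $u_j=u$.

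Next we check that $\hat h^2(L)=\vol(L^{-1})$. If the volume is zero this follows from \eqref{morse:eq} and \eqref{both:eq}. If it is positive then $X$ is a Moishezon surface, hence projective, and Serre duality gives $\dim H^2(X,L^k)=\dim H^0(X,L^{-k})+O(k)$.

One of $\hat h^0(L)$ and $\hat h^2(L)$ vanishes, so the Riemann--Roch theorem gives
\[
\hat h^1(L)=\vol(L)+\vol(L^{-1})-c_1(L)^2.
\]
This is the limit of $m_1(u_j)=m_0(u_j)+m_2(u_j)-c_1(L)^2$. Hence $m_q(u_j)\to\hat h^q(L)$ for $q=0,1,2$, and \eqref{conj:eq} follows from \eqref{morse:eq}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tmi:cor}]
Suppose first that $\eta\in\alpha$ and $\zeta\in\beta$ are semi-positive. By Theorem \ref{main:thm}(i) it is enough to show that
\begin{equation}\label{lower:eq}
m_0(u)\ge\alpha^n-n\,\alpha^{n-1}\beta
\end{equation}
for every smooth $u=\eta-\zeta+dd^cg$. We use an envelope, in the manner of \cite{WN}, together with the standard pointwise inequality
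\begin{equation}\label{point:eq}
S^n-nS^{n-1}\wedge\zeta\le(S-\zeta)^n_+,\quad S\ge0.
\end{equation}
To see \eqref{point:eq}, note that its left hand side is non-positive if $S$ is degenerate. If $S>0$ it equals $(1-\sum_i\mu_i)S^n$, where $\mu_i\ge0$ are the eigenvalues of $\zeta$ relative to $S$. This is non-positive unless all $\mu_i<1$, in which case it is at most $\prod_i(1-\mu_i)\,S^n=(S-\zeta)^n$.

For $\epsilon\in(0,1)$ put $\gamma=\eta+\epsilon\omega+dd^cg$ and $S=\gamma+dd^cP_\gamma\ge0$. Lemma \ref{env:lem} applies with $\rho=-g$. Almost everywhere, either $S$ is degenerate or $S-\zeta=u+\epsilon\omega$. Hence \eqref{point:eq} gives
\begin{equation}\label{eps:eq}
\int_X\bigl(S^n-nS^{n-1}\wedge\zeta\bigr)\le m_0(u+\epsilon\omega).
\end{equation}

The function $\min g-g$ is a competitor for $P_\gamma$, so $-\osc g\le P_\gamma\le0$. In each chart of a fixed finite atlas we have $0\le S\le dd^c(A|z|^2+P_\gamma)$, with $A$ independent of $\epsilon$. The Chern--Levine--Nirenberg inequality therefore bounds the integrals $\int_XS^i\wedge\omega^{n-i}$ uniformly in $\epsilon$. Now $S_0=S-\epsilon\omega=\eta+dd^c(g+P_\gamma)$ is closed and has a $C^{1,1}$ potential. Using Remark \ref{smooth:rem} and expanding in powers of $\epsilon$,
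\[
\alpha^n-n\,\alpha^{n-1}\beta=\int_X\bigl(S_0^n-nS_0^{n-1}\wedge\zeta\bigr)
=\int_X\bigl(S^n-nS^{n-1}\wedge\zeta\bigr)+O(\epsilon).
\]
Letting $\epsilon\to0$ in \eqref{eps:eq} gives \eqref{lower:eq}.

Finally suppose that $\omega$ is a K\"ahler form and $\alpha,\beta$ are nef. Adding the class of $\delta\omega$ to both makes them K\"ahler and leaves their difference unchanged. Apply the case just proved and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{deep:cor}]
Since $\cf^0_k(e^{-\tau k})\ge\dim H^0(X,L^k)$, the inner limit is at least $\vol(L)$ for every $\tau$. Given $\epsilon>0$, Theorem \ref{main:thm}(ii) provides a smooth $f$ with $m_0(\theta+dd^cf)\le\vol(L)+\epsilon$. If $\tau>\osc f$ then Lemma \ref{gauge:lem} gives $\cf^0_k(e^{-\tau k})\le\widetilde\cf^0_k(1)$ for large $k$. Applying \eqref{upper:eq} to the metric $he^{-f}$ shows that the inner limit is then at most $\vol(L)+\epsilon$.
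\end{proof}

\end{document}
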